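\documentclass[aps,floats]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Var}{\mathrm{Var}}
\begin{document}

\title{Essential singularities at the wetting and directed polymer transitions\\ on diamond lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine rigorously the critical behavior of two disordered polymer models on the diamond lattice of branching ratio $b$. Let $\theta=\ln2/\ln b$. For the wetting model with relevant or marginal disorder of any strength, the critical partition function $z_n$ does not reach a non-trivial fixed distribution. It tends to $1$, with $\E z_n^\theta-1\sim2/n$, and its tail has an explicit scaling form. The free energy vanishes as $\exp[-(K+o(1))/\sqrt{\beta-\beta_c}]$ with $0<K<\infty$. This proves the prediction of Tang and Chat\'e and of Derrida and Retaux for the diamond lattice itself. For the directed polymer with Gaussian energies and $b\ge4$, we prove the same singularity and show that the critical moment has order $1+\theta$. In both models the correlation length exponent $\nu$ is infinite.
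\end{abstract}

\maketitle

\section{Introduction}

\subsection{Exact renormalizations with frozen disorder}

The diamond lattice is built from one bond by replacing, $n$ times, every bond by $b$ parallel branches of two bonds. Its length is $2^n$. On this lattice the renormalization of a disordered polymer is an exact map on probability distributions. We want to know where this map sends a critical initial condition, and how long a nearly critical one takes to escape.

Two answers have been proposed. Monthus and Garel \cite{MG} argued for a non-trivial fixed distribution with a power-law tail of index $\mu$. For $b=5$ they measured $\mu\simeq0.45$, $\nu\simeq6.2$ for wetting, and $\mu\simeq1.6$, $\nu\simeq3.4$ for the directed polymer. Tang and Chat\'e \cite{TC} and Derrida and Retaux \cite{DR} predicted instead a wetting transition of Berezinskii-Kosterlitz-Thouless type.

Rigorous work on the second scenario has concerned the toy recursion
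\begin{equation}
\xi_{k+1}=(\xi_k^{(1)}+\xi_k^{(2)}-1)^+ \label{toy}
\end{equation}
and its solvable variants \cite{HMP,Lyu}. Throughout, superscripts label independent copies. For integer variables, the critical manifold of (\ref{toy}) is explicit \cite{CEGM}. The exponent $1/2$ of the essential singularity was proved in \cite{CDDHLS}, and the order $n^{-2}$ of $\Prob(\xi_n>0)$ at criticality in \cite{ACHS}. Ref.~\cite{Lyu} reports a recent proof, which we have not seen, of the sharp singularity for this integer model. The polymer recursions have no closed generating function equation, and their critical points are not known.

\subsection{Wetting on a disordered substrate}

For $b>2$, the reduced partition function obeys \cite{DHV}
\begin{equation}
z_{n+1}=\frac{z_n^{(1)}z_n^{(2)}+b-1}{b},\qquad z_0=e^{\chi-\beta\epsilon}. \label{wet}
\end{equation}
We assume that $\chi$ and $\epsilon$ have all exponential moments, that $\E e^\chi\le1$, and that $\Prob(\epsilon<0)>0$. The case $\chi=0$ with Gaussian $\epsilon$ is that of \cite{MG}. For $\epsilon=-1$, the parameter $\beta$ is the pinning field of \cite{GLT}. The free energy $F(\beta)=\lim2^{-n}\E\ln z_n$ is convex. It vanishes on an interval $[0,\beta_c]$ with $0<\beta_c<\infty$, and is positive beyond.

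Giacomin, Lacoin and Toninelli \cite{GLT,GLT2} proved that $\beta_c$ differs from its annealed value for $b\ge2+\sqrt2$, and that $z_n\to1$ for $\beta<\beta_c$. For Gaussian disorder, $F$ vanishes at least quadratically \cite{LT}. The limit of $z_n$ at $\beta_c$ and the true singularity of $F$ are listed as open problems in \cite{GLT}. We solve both. Set
\[
\theta=\frac{\ln2}{\ln b}\in(0,1).
\]

\noindent{\bf Theorem 1.} {\it Assume that, at $\beta_c$, either $b\ge2+\sqrt2$ and $z_0$ is not constant, or $\E z_0>b-1$.

(a) At $\beta_c$, $z_n\to1$ in probability, $\E z_n^\theta-1\sim2/n$, and $\E z_n^s\to\infty$ for every $s>\theta$. For $0\le x_1<x_2$,
\begin{equation}
n\int_{nx_1}^{nx_2}2^x\,\Prob(z_n>b^x)\,dx\longrightarrow\frac4{\ln2}\int_{x_1}^{x_2}e^{-2x}dx. \label{profile}
\end{equation}

(b) The limit $\omega^2=\lim n^{-2}\,\partial_\beta\E[z_n^\theta\log_b(z_n/b)]\big|_{\beta_c}$ exists in $(0,\infty)$, and
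\begin{equation}
F(\beta)=\exp\Big[-\frac{K+o(1)}{\sqrt{\beta-\beta_c}}\Big]\quad\text{as }\beta\downarrow\beta_c,\qquad K=\frac{\pi\ln2}{\omega}. \label{BKT}
\end{equation}}

The second hypothesis says that the quenched and annealed critical points differ. The theorem therefore also covers strong disorder for $b<2+\sqrt2$.

\subsection{Directed polymer in a random medium}

With standard Gaussian energies $\epsilon$, the partition function divided by its mean obeys \cite{CD}
\begin{equation}
W_{n+1}=\frac1b\sum_{a=1}^bW_n^{(2a-1)}W_n^{(2a)},\qquad W_0=e^{-\beta\epsilon-\beta^2/2}. \label{dp}
\end{equation}
See \cite{LM} for the phase diagram of the variant with site disorder. Let $f(\beta)=-\lim2^{-n}\E\ln W_n$ be the gap between the annealed and quenched free energies, and let $\beta_c=\sup\{\beta:f(\beta)=0\}$.

\medskip
\noindent{\bf Theorem 2.} {\it Let $b\ge4$ be an integer. At $\beta_c$, $W_n\to1$ in probability, $\E W_n^{1+\theta}-1\sim2/n$, and all higher moments diverge. As $\beta\downarrow\beta_c$, $f(\beta)=\exp[-(K'+o(1))/\sqrt{\beta-\beta_c}]$ for some $K'\in(0,\infty)$.}
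\medskip

In particular $T_c$ lies strictly below the transition temperature $T_2$ of the second moment, as anticipated in \cite{MG}.

\subsection{Organization of the paper}

Section \ref{crit} bounds the critical flow of the wetting model. Section \ref{near} finds its scaling limit and proves Theorem 1. Section \ref{poly} treats the directed polymer. Hypercubic lattices are discussed in Section \ref{hyper}, and we conclude in Section \ref{concl}. The Appendix proves two bounds on the toy recursion.

The positive constants $c,C$ may change from line to line, and $\asymp$ means equality up to such constants.

\section{Wetting: the flow at the critical point}\label{crit}

\subsection{Finite-size criterion and comparison with the toy recursion}

Let $r_n$ be the orbit of (\ref{wet}) started from $0$, and let $\eta_n=(2/b)^n$. From now on $n\ge1$, so that $z_n\ge r_n\ge1/2$ and $0\le1-r_n\le\eta_n$.

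With $Q_n=z_n^{(1)}z_n^{(2)}$ we have $Q_n/b\le z_{n+1}\le4Q_n$. Hence, as in \cite{GLT}, $2^{-n}\E\ln(z_n/b)$ increases to $F$ and $2^{-n}\E\ln(4z_n)$ decreases to $F$. We define the correlation length as $2^{n_*}$, where
\[
n_*=\inf\{n\ge1:\E\ln(z_n/b)>1\}.
\]
Then $F=0$ if and only if $n_*=\infty$, and $F\asymp2^{-n_*}$ when $n_*\ge2$.

Put $X_n=(\log_bz_n-c_n)^+$ with $c_n=-\sum_{k\ge n}\log_br_k$. From $z_{n+1}\ge Q_n/b$ and $z_n\ge r_n$ we get $X_{n+1}\ge(X_n^{(1)}+X_n^{(2)}-1)^+$. Also $\E X_n\le\E\log_bz_n+1\le4$ for $n<n_*$. Therefore
\begin{equation}
\text{the recursion (\ref{toy}) started from $\xi_0=X_n$ has $\E\xi_k\le4$ whenever $n+k<n_*$.} \label{comp}
\end{equation}
If $F=0$, the bound (\ref{A1}) of the Appendix gives $\Prob(z_n>y)\le Cy^{-\theta}$. The moments of order $0\le s<\theta$ are then bounded in $n$.

\subsection{Renormalization of the non-integer moments}

The variables $s$ and $\lambda$ are always related by $s=\theta+\lambda/\ln b$, so that $2b^{-s}=e^{-\lambda}$. Write $Y=\log_b(z_n/b)$ and $\langle\,\cdot\,\rangle_n=\E[z_n^\theta\,\cdot\,]$. Define
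\[
H_n(\lambda)=2\E(z_n/b)^s=\langle e^{\lambda Y}\rangle_n,\qquad h_n(\lambda)=2(r_n/b)^s,\qquad v_n(\lambda)=H_n(\lambda)-h_n(\lambda).
\]
These functions are entire, and (\ref{wet}) gives
\begin{align}
H_{n+1}(\lambda)&=\tfrac12H_n(\lambda)^2+\rho_n(\lambda),\qquad\rho_n(\lambda)=2b^{-2s}\E[(Q_n+b-1)^s-Q_n^s],\label{Hrec}\\
v_{n+1}(\lambda)&=h_n(\lambda)v_n(\lambda)+\tfrac12v_n(\lambda)^2-V_n(\lambda).\label{vrec}
\end{align}
With $\psi_s(y)=s[y^{s-1}-(y+b-1)^{s-1}]$, we have
\begin{equation}
v_n(\lambda)=2b^{-s}s\int_{r_n}^\infty y^{s-1}\Prob(z_n>y)\,dy,\qquad V_n(\lambda)=2b^{-2s}\int_{r_n^2}^\infty\psi_s(y)\Prob(Q_n>y)\,dy. \label{rep}
\end{equation}
Both are non-negative for $0<s\le1$.

For $s\ge0$ we have $\rho_n\ge0$, so a single value $H_n(\lambda)>2$ forces divergence. If $F=0$, it follows that $H_n(\lambda)\le2$ for $0\le s<\theta$, and by continuity for $s=\theta$.

Fix $\lambda_0>0$ such that $0<\mathrm{Re}\,s<1$ on the disc $|\lambda|\le2\lambda_0$. On this disc $|\psi_s(y)|\le Cy^{\mathrm{Re}\,s-2}$ for $y\ge1/4$, with a matching lower bound for real $s$. Since $\Prob(Q_n>y)$ decreases, both sides of the following inequality compare with its integral over $[r_n^2,r_n^2+1]$:
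\begin{equation}
|V_n(\lambda)|\le CV_n(\lambda')\qquad(|\lambda|,|\lambda'|\le2\lambda_0,\ \lambda'\text{ real}). \label{Vcomp}
\end{equation}
On the same disc,
\begin{equation}
\rho_n(\lambda)=\tfrac12-\tfrac12(1-e^{-\lambda})^2-V_n(\lambda)+O(\eta_n), \label{rho}
\end{equation}
where the error is analytic and does not depend on the disorder.

When written without argument, $H_n$, $v_n$ and $V_n$ are taken at $\lambda=0$. We also set
\[
m_n=H_n'(0)=\langle Y\rangle_n,\qquad w_n=v_n+\eta_n,\qquad\Pi_n=\prod_{k=1}^{n-1}H_k .
\]
From the definitions and $v_n=\E[z_n^\theta-r_n^\theta]$ one reads off
\begin{equation}
\langle e^{2\lambda_0|Y|}1_{Y<0}\rangle_n\le C,\qquad\langle1_{Y\ge0}\rangle_n\le Cv_n,\qquad\langle(Y+1)1_{Y<0}\rangle_n\le C\sqrt{v_n}. \label{bulk}
\end{equation}

\subsection{An approximate equation for the critical manifold}

For the integer toy model, criticality is equivalent to $m_n=0$ \cite{CEGM}. Our substitute is
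\begin{equation}
F=0\ \Rightarrow\ m_n\le Cw_n,\qquad\qquad F>0\ \Rightarrow\ m_n\ge-Cw_n, \label{cone}
\end{equation}
for all $n$, with $C$ depending only on $b$.

To prove it, take $-\lambda_0\le\lambda\le0$. Cauchy's estimate and (\ref{Vcomp}) give $|V_n'(\lambda)|\le C_0V_n(\lambda)$, while (\ref{vrec}) gives $v_{n+1}(\lambda)\le H_n(\lambda)v_n(\lambda)-V_n(\lambda)$. Put $A_n^\pm(\lambda)=\pm H_n'(\lambda)-C_0v_n(\lambda)$. The derivative of $-\frac12(1-e^{-\lambda})^2$ is non-negative and vanishes at $0$. Differentiating (\ref{Hrec}) and (\ref{rho}), we find
\[
A^+_{n+1}(\lambda)\ge H_n(\lambda)A^+_n(\lambda)-C\eta_n,\qquad A^-_{n+1}(0)\ge H_nA^-_n(0)-C\eta_n .
\]
Now $H_k(\lambda)\ge e^{|\lambda|}r_k$ and $\prod r_k>0$. So there is a constant $C_1$ such that, if one of these sequences exceeds $C_1\eta_n$ at time $n$, it exceeds $ce^{|\lambda|(k-n)}$ at all times $k\ge n$.

Suppose $A_n^+(0)>C_1\eta_n$. The same then holds at some $\lambda<0$, where $H_k'(\lambda)$ must diverge. This is impossible if $F=0$, since the moments of order below $\theta$ are bounded.

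Suppose $A_n^-(0)>C_1\eta_n$. Then $m_k<0$ for all $k\ge n$. Both $z_k^\theta$ and $Y$ increase with $z_k$, so $H_k\E Y\le m_k<0$, and $F=0$. This proves (\ref{cone}).

For the rest of this section, $\beta=\beta_c$. By continuity in $\beta$, both bounds in (\ref{cone}) hold there:
\begin{equation}
|m_n|\le Cw_n,\qquad\langle|Y|\rangle_n\le C. \label{mcrit}
\end{equation}

\subsection{Absence of a critical fixed distribution}\label{global}

We show that $\liminf v_n=0$. This is the only place where the hypothesis of Theorem 1 is used. Let
\[
\mu=\sup\{s\ge0:\sup_n\E z_n^s<\infty\}\ge\theta .
\]

\subsubsection{Constraints from criticality}

The first two moments satisfy
\begin{equation}
\E z_{n+1}=\frac{(\E z_n)^2+b-1}b,\qquad\Var\,z_{n+1}\ge\frac{2(\E z_n)^2\,\Var\,z_n+(\Var\,z_n)^2}{b^2}. \label{mom}
\end{equation}
We have $\E z_0\ge b-1$, since otherwise the means would stay bounded for some $\beta>\beta_c$. If $\E z_0>b-1$, the mean diverges. If $\E z_0=b-1$, then by hypothesis $2(b-1)^2\ge b^2$ and $\Var\,z_0>0$, so the variance diverges. The condition $H_n(\lambda)>2$ is open in $\lambda$. Hence $\mu<1$ in the first case and $\mu<2$ in the second. In the second case Jensen's inequality also gives
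\begin{equation}
H_n(\lambda)\ge2^{1-s/2}\qquad(1\le s<2). \label{low1}
\end{equation}

Next let $\theta<s\le1$, and suppose that $v_n(\lambda)<2(1-e^{-\lambda})$ for some $n$. This remains true for some $\beta>\beta_c$. There (\ref{vrec}) shows that $v_k(\lambda)$ is non-increasing for $k\ge n$, so $F=0$, a contradiction. (This is a form of the fractional moment criterion of \cite{GLT}.) Thus
\begin{equation}
H_n(\lambda)\ge2-e^{-\lambda}-\eta_n\qquad(\theta<s\le1). \label{low2}
\end{equation}

Assume now, for a contradiction, that $\liminf v_n>0$. Then there are $\delta>0$ and $n_0$ such that
\begin{equation}
H_n(\lambda)\ge1+\delta\qquad(n\ge n_0,\ \mu-\delta<s<\mu). \label{expand}
\end{equation}
For $\mu>\theta$ this follows from (\ref{low1}) or (\ref{low2}). For $\mu=\theta$ it follows from $H_n(\lambda)\ge H_n+\lambda m_n$ and (\ref{mcrit}).

\subsubsection{Analytic continuation beyond $\mu$}

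On a complex disc around $s=\mu$, the functions $\rho_n$ are bounded uniformly in $n$, because
\begin{equation}
|(Q_n+b-1)^s-Q_n^s|\le C\big(1+Q_n^{(\mathrm{Re}\,s-1)^+}\big). \label{gain}
\end{equation}
Take $s_1<\mu$ close to $\mu$. Let $a_{n,j}$ be the Taylor coefficients of $H_n(\lambda)$ in powers of $s-s_1$, and let $a_j=\sup_{n\ge n_0}|a_{n,j}|$. Each $a_j$ is finite since $s_1<\mu$, and $a_0\le2$. For $j\ge1$, (\ref{Hrec}) gives
\[
a_{n,0}|a_{n,j}|\le|a_{n+1,j}|+\tfrac12\sum_{i=1}^{j-1}|a_{n,i}a_{n,j-i}|+C^j .
\]
Taking the supremum and using (\ref{expand}), we obtain $\delta a_j\le\frac12\sum_{i=1}^{j-1}a_ia_{j-i}+C^j$.

The series $\sum_{j\ge1}a_jx^j$ is therefore majorized by the solution of $\delta a=a^2/2+Cx/(1-Cx)$ that vanishes at $x=0$. Its radius of convergence is positive and independent of $s_1$. For $s_1$ close enough to $\mu$, this bounds a moment of order larger than $\mu$, contrary to the definition of $\mu$. Hence $\liminf v_n=0$.

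\subsection{Decay of the critical moment}

We now prove that
\begin{equation}
\Pi_n\asymp n^2,\qquad v_n\asymp1/n,\qquad|m_n|\le C/n. \label{apriori}
\end{equation}
The idea of comparing $\Pi_n$ with a truncated third moment comes from the toy model \cite{CEGM,CDHLS,CDDHLS}. We use
\[
J_n(\lambda)=\Big\langle\frac{\sinh\lambda Y-\lambda Y}{\lambda^3}\Big\rangle_n,\qquad L_n(\lambda)=\Big\langle\frac{\cosh\lambda Y-1}{\lambda^2}\Big\rangle_n ,
\]
so that $H_n(\lambda)=H_n+\lambda m_n+\lambda^2L_n(\lambda)+\lambda^3J_n(\lambda)$. Take the odd part of (\ref{Hrec}) and subtract its linear term. Using (\ref{Vcomp}), (\ref{rho}) and $V_n\le H_nv_n$, we get for $|\lambda|\le\lambda_0$
\begin{equation}
J_{n+1}=(H_n+\lambda^2L_n)J_n+m_nL_n+\tfrac12+O(|\lambda|^2+w_n). \label{Jrec}
\end{equation}

By (\ref{mcrit}), $\langle Y+1\rangle_n\ge1-Cw_n$. By (\ref{bulk}) and H\"older's inequality, $\langle Y+1\rangle_n\le C\sqrt{v_n}+Cv_n^{2/3}(1+J_n(0)^+)^{1/3}$. Hence
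\begin{equation}
w_n^2\,\big(1+J_n(0)^+\big)\ge c. \label{holder}
\end{equation}
In particular $J_n(0)$ is unbounded above, by Section \ref{global}.

\subsubsection{Upper bound on $\Pi_n$}

Take $\lambda=i\gamma$ with $\gamma\ge0$ small. From $\langle|Y|\rangle_n\le C$ we get $0\le\gamma^2L_n\le C\gamma$ and $\gamma^2J_n\le C$. The inequality $(1-\cos y)^2\le C|y|\,|y-\sin y|$, Cauchy-Schwarz and (\ref{bulk}) give $L_n^2\le C(1+J_n^+)$. So whenever $J_n\ge1$, (\ref{Jrec}) yields $J_{n+1}\ge(1-C\gamma)H_nJ_n-Cw_n\sqrt{J_n}$, and then
\begin{equation}
\sqrt{J_{n+1}^+}\ge\sqrt{(1-C\gamma)H_nJ_n}-Cw_n. \label{sq}
\end{equation}
Since $H_j\ge r_j(1+v_j)$ and $v_j\le2$, a telescoping sum shows that, uniformly in $n_0$,
\begin{equation}
\sum_{j\ge n_0}w_j\sqrt{\Pi_{n_0}/\Pi_{j+1}}\le C. \label{tele}
\end{equation}
Iterating (\ref{sq}) for $n_0\le n\le1/\gamma$, as long as $J\ge1$, gives
\[
\sqrt{J_n^+}\ge\sqrt{\Pi_n/\Pi_{n_0}}\,\big(c\sqrt{J_{n_0}}-C\big).
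\]
Here $\Pi_n/\Pi_{n_0}\ge c$, and no constant depends on $n_0$. Choose $n_0$ with $J_{n_0}(0)$ so large that the right side always exceeds $1$, for all small $\gamma$. Then $J_n(i\gamma)\ge\max(1,c\Pi_n)$ for $n_0\le n\le1/\gamma$. The choice $\gamma=1/n$ gives $\Pi_n\le Cn^2$.

\subsubsection{Lower bound on $\Pi_n$}

Now take $\lambda=0$ and $n\ge n_0$. By (\ref{holder}), the constant in (\ref{Jrec}) is at most $Cw_n\sqrt{J_n}$. Hence $\sqrt{J_{n+1}}\le\sqrt{H_nJ_n}+Cw_n$, and (\ref{tele}) gives $J_n(0)\asymp\Pi_n$.

Equation (\ref{holder}) now reads $w_n\ge c\Pi_n^{-1/2}\ge c/n$. Thus $\eta_n$ is negligible and $H_n-1\ge c\Pi_n^{-1/2}$ for large $n$. It follows that $\sqrt{\Pi_{n+1}}\ge\sqrt{\Pi_n}+c$, so $\Pi_n\asymp n^2$.

Consequently $\sum_{n/2\le j\le n}v_j\le C$. As $v_j/\Pi_j$ is non-increasing, $v_n\le C/n$. This proves (\ref{apriori}). It also shows that $z_n\to1$ in probability. Since $J_n(0)\to\infty$, all moments of order above $\theta$ diverge.

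Finally, the increments of $J_n(0)/\Pi_n$ are $O(n^{-2})$ by (\ref{Jrec}). So this ratio has a finite positive limit.

\section{Wetting: the flow near the critical point}\label{near}

\subsection{Linearized renormalization}\label{lin}

Attach to each bond a variable $\phi$ with all exponential moments. We start from $z_0=z_0^c\,e^{u\phi}$ with $0\le u\le N^{-2}$, where the superscript $c$ marks critical quantities. A change of temperature corresponds to $\phi=-\epsilon$.

We claim that there is $t_0\in(0,1]$ such that, for large $N$, all these $u$ and all $n\le t_0N$,
\begin{equation}
|v_n-v_n^c|\le Cn/N^2,\qquad|m_n-m_n^c|\le Cn^2/N^2. \label{resp}
\end{equation}
We argue by induction. Assume only that $|v_k-v_k^c|\le1/N$ and $|m_k-m_k^c|\le k/N$ for all $k<n$ and all $u$. Then, with $\delta_k=1/k+k/N$,
\begin{equation}
\Pi_k\asymp k^2\quad(k\le n),\qquad v_k\le C/k,\quad|m_k|\le C\delta_k\quad(k<n). \label{boot}
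\end{equation}
We will deduce (\ref{resp}) with a constant independent of small $t_0$. The induction then closes once $Ct_0\le1$.

\subsubsection{One-step inequalities}

Let a dot denote the derivative in the direction $\phi^+$ or $\phi^-$, so that $\dot z_k\ge0$. The derivative $\partial_u$ is the difference of the two. We have $\dot v_k(\lambda)=e^{-\lambda}s\,\E[z_k^{s-1}\dot z_k]$ and $\dot V_k(\lambda)=2b^{-2s}\E[\psi_s(Q_k)\dot Q_k]$, and
\begin{equation}
\dot v_{k+1}(\lambda)=H_k(\lambda)\dot v_k(\lambda)-\dot V_k(\lambda),\qquad\dot m_{k+1}=H_k\dot m_k+m_k\dot v_k-\dot V_k'(0). \label{dot}
\end{equation}
For $-\lambda_0\le\lambda\le0$,
\begin{gather}
0\le\dot v_k(\lambda)\le C\dot v_k,\qquad0\le\dot V_k(\lambda)\le C\dot V_k,\qquad|\dot V_k'(0)|\le C\dot v_k(-\lambda_0),\label{dot1}\\
\dot v_k\le C\dot v_k(\lambda)+|\lambda\dot m_k|.\label{dot2}
\end{gather}
The first two bounds use $z_k\ge1/2$ and $\psi_s(y)\asymp y^{s-2}$. For the third, let $s_0$ correspond to $-\lambda_0$. The kernel of $\dot V_k'(0)$ is at most $Cy^{\theta-2}(1+|\ln y|)\le Cy^{s_0-1}$, and $\E[Q_k^{s_0-1}\dot Q_k]=2\E[z_k^{s_0}]\,\E[z_k^{s_0-1}\dot z_k]$. Inequality (\ref{dot2}) follows by bounding the convex function $\dot v_k(\lambda)/s$ below by its tangent at $0$.

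\subsubsection{Dyadic blocks}

Set $p_k=\dot m_k/\Pi_k$ and $q_k=k\dot v_k/\Pi_k$. Let $k$ be large and $k\le k'\le\min(2k,n)$. The sums below run over $k\le j<k'$.

By (\ref{dot}), $\dot v_j/\Pi_j$ is non-increasing and $\sum\dot V_j\le C\dot v_k$. For $-\lambda_0\le\lambda\le-1/k$ we have $H_j(\lambda)\ge1+|\lambda|/2$. Summing (\ref{dot}) and using (\ref{dot1}) gives
\begin{equation}
\frac{|\lambda|}2\sum\dot v_j(\lambda)\le\dot v_{k'}(\lambda)+\sum\dot V_j(\lambda)\le C\dot v_k. \label{flux}
\end{equation}
At $\lambda=-\lambda_0$ this yields $\sum|\dot V_j'(0)|\le C\dot v_k$. By (\ref{boot}) and (\ref{dot}),
\begin{equation}
|p_{k'}-p_k|\le C\delta_kq_k. \label{p}
\end{equation}

Next take $k'=2k$ and $\lambda=-A/k$. By (\ref{flux}), some $j$ has $\dot v_j(\lambda)\le C\dot v_k/A$. Then (\ref{dot2}) gives $q_{2k}\le2k\dot v_j/\Pi_j\le Cq_k/A+2A|p_j|$. Fix $A$ large, then $k_1$ large and $t_0$ small. With (\ref{p}) we obtain
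\begin{equation}
q_{2k}\le\tfrac1{16}q_k+C_2|p_k|\qquad(k\ge k_1). \label{q}
\end{equation}

So $\max(|p_k|,q_k/2C_2)$ is multiplied by at most $1+C\delta_k$ when $k$ doubles. The sum of $\delta_k$ over a dyadic sequence below $N$ is at most $4$, and the values for $k\le k_1$ are bounded by continuity. Hence $p_k$ and $q_k$ are bounded along this sequence. By (\ref{p}) and $q_{k'}\le2q_k$, they are bounded for all $k\le n$. Integration in $u$ proves (\ref{resp}).

Summing (\ref{p}) over blocks also gives $|p_n-p_k|\le C(1/k+n/N)$ for $k_1\le k\le n$. Therefore
\[
\kappa(\phi)=\lim_{n\to\infty}\Pi_n^{-1}\,\partial_um_n\big|_{u=0}
\]
exists and is linear in $\phi$. For fixed $k$, $p_k$ is continuous in $u$. Moreover $\Pi_n/\Pi_n^c=1+O(n^2/N^2)$ by (\ref{resp}). So for $u=N^{-2}$, $n=\lfloor Nt\rfloor$, $0<t\le t_0$ and $N\to\infty$,
\begin{equation}
m_n=N^{-2}\,\Pi_n^c\,\big(\kappa(\phi)+O(t)\big)+o(1). \label{mlin}
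\end{equation}

\subsection{Positivity of the response coefficient}\label{pos}

Take $t$ small in (\ref{mlin}) and compare with (\ref{cone}), where $w_n\to0$. For small $u>0$ we find
\begin{equation}
\kappa(\phi)>0\ \Rightarrow\ F>0,\qquad\qquad\kappa(\phi)<0\ \Rightarrow\ F=0. \label{sign}
\end{equation}

Consider first $\phi=1$ at $u=0$, where one may take $\delta_k=1/k$. Suppose that $\kappa(1)=0$, and put $\bar q_k=\sup_{j\ge0}q_{2^jk}$. Then (\ref{p}) gives $|p_k|\le C\bar q_k/k$, and (\ref{q}) gives $\bar q_{2k}\le\bar q_k/8$ for large $k$. Hence $\dot v_k=O(k^{-2})$ along a dyadic sequence.

On the other hand, $z_k-r_k$ is a polynomial in the bond weights with non-negative coefficients and no constant term. So $\dot z_k\ge z_k-r_k$, and
\begin{equation}
\dot v_k\ge cv_k\ge c/k. \label{nondeg}
\end{equation}
Thus $\kappa(1)\ne0$. Lowering $z_0$ cannot make $F$ positive, so (\ref{sign}) gives $\kappa(-1)\le0$. Hence $\kappa(1)>0$.

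Now take $\phi=a+\epsilon$ with $a=\beta_c^{-1}\ln(b-1)>0$. The free energy is convex in $u$. It vanishes at $u=0$, and also at $u=\beta_c$, where $\E z_0=(b-1)\E e^\chi\le b-1$. It therefore vanishes in between, and (\ref{sign}) gives $\kappa(a+\epsilon)\le0$. We conclude that
\[
\kappa:=\kappa(-\epsilon)\ge a\,\kappa(1)>0 .
\]

\subsection{Moments slightly above the critical order}

For $n\le t_0N$ we show that
\begin{equation}
v_n(\lambda)\le C/n\qquad(0\le\lambda\le c_0/n), \label{above}
\end{equation}
with $c_0>0$ small. For $k\le n$, separating $|Y|\le k$ from $|Y|>k$ gives
\[
\frac{\cosh\lambda Y-1}{\lambda^2}\le Ck|Y|+\frac Ck\,\frac{|\sinh\lambda Y-\lambda Y|}{\lambda^3}.
\]
Put $y_k=1+J_k(\lambda)^+/\Pi_k$. By (\ref{bulk}) and (\ref{boot}), $L_k(\lambda)\le Cky_k$. Then (\ref{Jrec}) gives
\[
y_{k+1}\le(1+C\delta_k/k)\,y_k+C\lambda^2k\,y_k^2 .
\]
We have $\sum_{k\le N}\delta_k/k\le C$ and $\sum_{k\le n}\lambda^2k\le c_0^2$. By induction, $y_k$ stays bounded if $c_0$ is small. Hence $H_n(\lambda)-H_n=\lambda m_n+\lambda^2L_n+\lambda^3J_n\le C/n$, which proves (\ref{above}).

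\subsection{Scaling limit}\label{scal}

Let $\beta=\beta_c$ or $\beta=\beta_c+N^{-2}$, and define
\[
U_N(t,\zeta)=Nv_n(\zeta/N),\qquad n=\lfloor Nt\rfloor .
\]
By (\ref{rep}), $U_N$ is asymptotically the Laplace transform of a positive measure carried by $[-1/N,\infty)$:
\begin{equation}
U_N(t,\zeta)=(1+o(1))\,N\ln2\int_{\log_br_n}^\infty e^{\zeta x/N}\,2^x\,\Prob(z_n>b^x)\,dx. \label{lap}
\end{equation}

\subsubsection{Limit equation}

Suppose that $T\ge t_0$ and $\zeta_0\le0$ are such that
\begin{equation}
U_N(\cdot,\zeta_0)\text{ is bounded on }[t_0,T],\text{ uniformly for large }N. \label{adm}
\end{equation}
This holds for $T=t_0$ and any $\zeta_0\le0$. By (\ref{above}) and (\ref{lap}), $\limsup|U_N|\le C/t$, locally uniformly on
\[
\Omega=\{0<t\le t_0,\ \mathrm{Re}\,\zeta<c_0/t\}\cup\{0<t\le T,\ \mathrm{Re}\,\zeta\le\zeta_0\}.
\]
By (\ref{Vcomp}), $V_k(\zeta/N)=(1+O(1/N))V_k$. Let $\mathcal V_N$ be the non-decreasing function that vanishes at $t_0$ and jumps by $NV_k$ at time $(k+1)/N$. Summing (\ref{vrec}), we see that $(U_N,\mathcal V_N)$ satisfies
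\begin{equation}
U(t,\zeta)-U(\tau,\zeta)=\int_\tau^t\big(\tfrac12U^2-\zeta U\big)\,d\sigma-\mathcal V(t)+\mathcal V(\tau) \label{ric}
\end{equation}
up to an error $o(1)$. The same sum at $\zeta_0$ shows that $\mathcal V_N$ is locally bounded on $(0,T]$.

By the theorems of Helly and Montel, there is a subsequence along which $\mathcal V_N$ converges pointwise and $U_N(\tau,\cdot)$ converges on $\mathrm{Re}\,\zeta<c_0/\tau$, for a sequence of times $\tau\downarrow0$. Gronwall's lemma extends the convergence to all of $\Omega$. The limit solves (\ref{ric}), and for $\tau\le t_0$,
\begin{equation}
|U|\le\frac Ct\ \text{ on }\Omega,\qquad\mathcal V(T)-\mathcal V(\tau)\le\frac C\tau,\qquad\exp\int_\tau^{t_0}U(\sigma,0)\,d\sigma\asymp\tau^{-2}. \label{lim}
\end{equation}
The second bound follows from the first and (\ref{ric}). The third is the limit of $\Pi_n\asymp n^2$.

Equation (\ref{ric}) is the Laplace transform of the continuum equation of Derrida and Retaux, who found its exponential solutions \cite{DR}. We show that (\ref{lim}) excludes all other solutions.

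\subsubsection{Classification of the solutions}

We linearize the Riccati equation, as was done for self-similar solutions in \cite{CDDS}. We then apply Liouville's theorem, in the spirit of uniqueness proofs in inverse spectral theory \cite{Ben}. On $\Omega$, define
\[
g(t,\zeta)=\lim_{\tau\downarrow0}\exp\Big(\frac12\int_\tau^{t_0}U(\sigma,0)\,d\sigma-\frac12\int_\tau^tU(\sigma,\zeta)\,d\sigma\Big).
\]
Cauchy's estimate gives $|U(\sigma,\zeta)-U(\sigma,0)|\le C|\zeta|$ for $\sigma\le t_0$ and $|\zeta|\le c_0/2\sigma$. So the limit exists. For $\tau\le t_0$, the function $g(\tau,\cdot)$ is analytic, and $|g(\tau,\zeta)|\asymp1/\tau$ when $|\zeta|\le c_0/2\tau$.

We have $\partial_tg=-Ug/2$, and (\ref{ric}) becomes, in the sense of distributions,
\begin{equation}
\partial_t^2g+\zeta\,\partial_tg=\tfrac12\,g\,\mathcal V'. \label{linear}
\end{equation}
With $E_\zeta(t)=(1-e^{-\zeta t})/\zeta$, the integral form is
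\begin{equation}
g(t,\zeta)=g(\tau,\zeta)\big[1-\tfrac12U(\tau,\zeta)E_\zeta(t-\tau)\big]+\frac12\int_\tau^tE_\zeta(t-\sigma)\,g(\sigma,\zeta)\,d\mathcal V(\sigma). \label{volt}
\end{equation}
The kernel is entire in $\zeta$ and vanishes at $\sigma=t$. Picard iteration therefore gives a unique solution on $[\tau,T]$, analytic for $\mathrm{Re}\,\zeta<c_0/\tau$. Since $\tau$ is arbitrary, $g(t,\cdot)$ extends to an entire function for every $t\le T$.

To bound this function at large $|\zeta|$, choose $\tau=c_0/2|\zeta|$. Then $g(\tau,\zeta)$, $U(\tau,\zeta)$ and $\mathcal V(T)-\mathcal V(\tau)$ are all $O(|\zeta|)$. There are two cases.

(i) If $\mathrm{Re}\,\zeta\ge\zeta_0$, then $|E_\zeta|\le C/|\zeta|$. Gronwall's lemma applied to (\ref{volt}) gives $|g(t,\zeta)|\le C|\zeta|$.

(ii) If $\mathrm{Re}\,\zeta\le\zeta_0$, the bound $|U|\le C/\sigma$ holds up to time $t$. Thus $|g(t,\zeta)|\le|g(\tau,\zeta)|(t/\tau)^C\le C|\zeta|^{C+1}$.

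By Liouville's theorem $g(t,\cdot)$ is a polynomial, and by (i) its degree is at most one. Write $g=g_0(t)-g_1(t)\zeta$ and identify the powers of $\zeta$ in (\ref{linear}):
\[
g_1'=0,\qquad g_0'=-\tfrac12g_1\mathcal V',\qquad g_0''=\tfrac12g_0\mathcal V'.
\]
Since $g_0\asymp1/t$ near $0$, the constant $g_1$ is not zero. The real function $D=g_0/g_1$ satisfies $D''=-DD'$, so $D'=-D^2/2-2\omega^2$ for a real constant $\omega^2$. It diverges at $t=0$, which determines it. The monotone function $\mathcal V$ has derivative $-2D'$, so it is continuous on $(0,T)$, and so is $U$. Hence, on $\Omega$ and for $t<T$,
\begin{equation}
U(t,\zeta)=\frac{B(t)}{D(t)-\zeta},\qquad D(t)=2\omega\cot\omega t,\qquad B(t)=\frac{4\omega^2}{\sin^2\omega t}. \label{sol}
\end{equation}

\subsubsection{Identification of $\omega$}

For $t<t_0$, we have $m_{\lfloor Nt\rfloor}\to\partial_\zeta U(t,0)-1=\tan^2\omega t$.

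At $\beta_c$, $m_n\to0$, so $\omega=0$ for every subsequence. This means that
\[
n\,v_n(\zeta/n)\to\frac4{2-\zeta}\qquad(\mathrm{Re}\,\zeta<c_0).
\]
At $\zeta=0$ we get $\E z_n^\theta-1\sim2/n$. The continuity theorem for Laplace transforms, applied to (\ref{lap}), gives (\ref{profile}). This completes the proof of Theorem 1(a).

The coefficient of $\zeta^3$ gives $J_n(0)\sim n^2/4$. Since $J_n(0)/\Pi_n$ converges, $\Pi_n^c\sim c_*n^2$ for some $c_*>0$.

At $\beta=\beta_c+N^{-2}$, (\ref{mlin}) now gives $\tan^2\omega t=c_*t^2(\kappa+O(t))$. Thus $\omega^2=c_*\kappa>0$ for every subsequence. This is the constant of Theorem 1(b).

\subsection{Divergence of the correlation length}\label{len}

It remains to prove that, at $\beta=\beta_c+N^{-2}$,
\begin{equation}
n_*\sim\pi N/\omega. \label{nstar}
\end{equation}

{\it Lower bound.} Fix $T_1\in(t_0/2,\pi/\omega)$ and $\zeta_0<\min(0,D(T_1))$. On $[t_0/2,T_1]$, the function $B/(D-\zeta_0)$ is bounded by some $M_1$. Since $V_k(\lambda)\ge0$ in (\ref{vrec}), $U_N(\cdot,\zeta_0)$ needs a time at least $c(M_1,\zeta_0)>0$ to climb from $2M_1$ to $4M_1$. So if (\ref{adm}) holds for some $T\le T_1$, then (\ref{sol}) shows that it holds for a time larger by a fixed amount. After finitely many steps it holds beyond $T_1$.

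Thus (\ref{sol}) is valid for every $t<\pi/\omega$ and all sufficiently negative $\zeta$. For $n=\lfloor Nt\rfloor$ we get $v_n(\zeta/N)\to0$. Jensen's inequality then gives $\E\ln(z_n/b)<0$ for large $N$, so $n_*>n$.

{\it Upper bound.} Suppose that $n_*>N(\pi/\omega+\delta)$ along a sequence, for some $\delta>0$. Take $t\in(\pi/2\omega,\pi/\omega)$, so that $D(t)<0$, and let $n=\lfloor Nt\rfloor$. In the variable $x/N$, the measure in (\ref{lap}) converges vaguely to the density $B(t)e^{-D(t)x}\ge B(t)$ on $x>0$.

Let $\ell$ be the largest power of two not exceeding $\lfloor N\delta\rfloor/12$. For large $N$ we have $c_n\le2$, and therefore
\[
\ell\sum_{\ell\le y<2\ell}2^y\,\Prob(X_n\ge y)\ge\frac\ell8\int_{\ell+2}^{2\ell+2}2^x\,\Prob(z_n>b^x)\,dx\ge c\,\delta^2B(t),
\]
with $c$ independent of $t$. By (\ref{comp}) and (\ref{A2}), the left side is at most $1536$. But $B(t)\to\infty$ as $t\uparrow\pi/\omega$, a contradiction.

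This proves (\ref{nstar}). Since $F\asymp2^{-n_*}$, Theorem 1(b) follows.

\section{Directed polymer on the diamond lattice}\label{poly}

\subsection{Reduction to a wetting recursion}

We use size-biasing, a standard tool for polymers \cite{Bir}. Define the law of $z_n$ by $\E\Phi(z_n)=\E[W_n\Phi(W_n)]$. Let $P_n=W_n^{(1)}W_n^{(2)}$, and let $\Sigma_n$ be an independent sum of $b-1$ copies of $P_n$. By symmetry between the branches, (\ref{dp}) gives, in law,
\[
z_{n+1}=\frac{z_n^{(1)}z_n^{(2)}+\Sigma_n}b,\qquad\E\Sigma_n=b-1 .
\]

Put $S_n=|\nabla W_n|^2/\beta$ and $\tilde S_n=|\nabla P_n|^2/\beta$, the gradients being taken in the energies. Both $W_n$ and $P_n$ are affine in each bond weight. Gaussian integration by parts therefore gives
\begin{equation}
\partial_\beta\E\Phi(W_n)=\E[\Phi''(W_n)S_n],\qquad\partial_\beta\E\Phi(P_n)=\E[\Phi''(P_n)\tilde S_n]. \label{ibp}
\end{equation}
In particular, $f$ and $\E\ln z_n=\E[W_n\ln W_n]\ge0$ are non-decreasing in $\beta$.

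We define $F,n_*,H_n,v_n,V_n$ from $z_n$ as before, now with $r_n=1$ and with $\Sigma_n$ in place of $b-1$ in $\rho_n$. Again $F=0$ if and only if $n_*=\infty$. For the moment, $\beta_c$ denotes the endpoint of the closed interval $\{\beta\ge0:n_*=\infty\}$. It is positive and finite because $\E z_0=e^{\beta^2}$ and $\E\ln z_0=\beta^2/2$.

The identities (\ref{Hrec}), (\ref{vrec}) and (\ref{rho}) are unchanged. Beyond these, Sections \ref{crit} and \ref{near} used the model only through the following facts:

(i) the comparison (\ref{comp});

(ii) the signs of $v_n(\lambda)$ and $V_n(\lambda)$, and Eqs.~(\ref{Vcomp}), (\ref{bulk}), (\ref{mom}), (\ref{gain}) and (\ref{lap});

(iii) the bounds (\ref{dot1}) and (\ref{dot2}), and the inequality $\kappa>0$.

We check them in this order.

\subsection{Comparison with the toy recursion}

Let $x=\log_bz_n$, $d=2/\ln b\le2$ and $X_n=(x-d)^+$. Let $\mathcal A=\{x>d\}$ and $p=\Prob(\mathcal A)$. From $W\ln W\ge W-1$ and $\E W=1$ we get $\E[x;\mathcal A^c]\ge-dp/2$. In particular $\E X_n\le\E x\le4$ for $n<n_*$.

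Fix $y\ge0$ and put $\Phi(a)=(a-1-y)^+$. Then $\E(X_{n+1}-y)^+\ge\E\Phi(x^{(1)}+x^{(2)}-d)$. We compare this with $\E\Phi(X_n^{(1)}+X_n^{(2)})$ by convexity.

The event that both copies lie in $\mathcal A$ contributes a gain of at least $dp\,\E[\Phi'(X_n);\mathcal A]$. Each of the two events where exactly one copy lies in $\mathcal A$ contributes a loss of at most half this amount. The remaining event contributes no loss.

So $X_{n+1}$ dominates $(X_n^{(1)}+X_n^{(2)}-1)^+$ in the increasing convex order. The recursion (\ref{toy}) preserves this order, and (\ref{comp}) follows.

\subsection{Estimates on the moments}

For $A\ge0$ of mean one, let $G_A(y)=\E(A-y)^+-(1-y)^+\in[0,1]$. This function increases on $[0,1]$ and decreases afterwards. Moreover $\E\Phi(A)-\Phi(1)=\int_0^\infty\Phi''G_A$. Thus
\[
v_n(\lambda)=e^{-\lambda}(\E W_n^{1+s}-1)=e^{-\lambda}s(1+s)\int_0^\infty y^{s-1}G_{W_n}(y)\,dy .
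\]
This gives (\ref{lap}) with $(1+\theta)G_{W_n}(b^x)$ in place of $\Prob(z_n>b^x)$. The integral now runs over all $x$, but the part $x<-\sqrt N$ is $o(1)$. For $y\ge1$ we have $G_{W_n}(y)\le\Prob(z_n>y)$, which is the inequality needed in Section \ref{len}.

Next, with $\Psi(y_1,\dots,y_b)=\sum y_a^{1+s}-(\sum y_a)^{1+s}$,
\[
V_n(\lambda)=2b^{-1-2s}\big[\E\Psi(P_n^{(1)},\dots,P_n^{(b)})-\Psi(1,\dots,1)\big].
\]
Replace the arguments by $1$ one at a time. The bracket becomes a sum of $b$ terms
\[
s(1+s)\int_0^\infty\E\big[y^{s-1}-(y+\sigma)^{s-1}\big]\,G_{P_n}(y)\,dy .
\]
In each term $\sigma\ge0$ has mean $b-1$, and in one of them $\sigma=b-1$. The terms are non-negative for $0<s\le1$. For $|\lambda|\le2\lambda_0$, the kernels are bounded in modulus by $C\min(y^{\mathrm{Re}\,s-1},y^{\mathrm{Re}\,s-2})$. Comparing with $\int_{1/2}^2G_{P_n}$ proves (\ref{Vcomp}).

We have $v_n=\E[W_n^{1+\theta}-1-(1+\theta)(W_n-1)]$. The integrand is of order $(W_n-1)^2$ on $[0,b]$ and of order $W_n^{1+\theta}$ beyond. This gives (\ref{bulk}).

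Equation (\ref{mom}) is immediate. In place of (\ref{gain}), the difference $|(Q_n+\Sigma_n)^s-Q_n^s|$ is at most $C(\Sigma_n^{\mathrm{Re}\,s}+\Sigma_nQ_n^{(\mathrm{Re}\,s-1)^+})$. Its mean is bounded near $s=\mu$, because $W_n$ has bounded moments of all orders in $[0,1+\mu)$.

All of Section \ref{crit} therefore applies.

\subsection{Linearized renormalization}

We first bound the negative moments. The arithmetic-geometric inequality and H\"older's inequality give
\[
\E W_{k+1}^{-2q}\le\big(\E W_k^{-2q/b}\big)^{2b}\le\Big[2^{2q/b}+\big(\E W_k^{-q}\big)^{2/b}\,\Prob(W_k<\tfrac12)^{1-2/b}\Big]^{2b}.
\]
If $0<q\le1$ and $\Prob(W_k<\frac12)$ is below a small constant, then $\E W_k^{-q}\le17$ implies $\E W_{k+1}^{-2q}\le17$. Also $\Prob(W_k<\frac12)\le Cv_k(\lambda)$ for real $|\lambda|\le\lambda_0$. We start at a fixed large $k$ with $q=2^{-j}$ small, and double $q$ at each step until it equals $1$. This gives
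\begin{equation}
\E W_k^{-2}\le C,\qquad\E\Sigma_k^{-2}\le C, \label{neg}
\end{equation}
for as long as $v_k(\lambda)$ stays small. In particular (\ref{neg}) holds for $k\le n$ under (\ref{boot}).

Now let $\beta=\beta_c+u$, and let the dot denote $\partial_\beta$. By (\ref{ibp}),
\[
\dot v_k(\lambda)=e^{-\lambda}s(1+s)\E[W_k^{s-1}S_k],\qquad\dot V_k(\lambda)=2b^{-2s}s(1+s)\E\big[(P_k^{s-1}-(P_k+\Sigma_k)^{s-1})\tilde S_k\big].
\]
Both are non-negative. Inequality (\ref{dot2}) follows from the convexity of $\dot v_k(\lambda)/s(1+s)$.

The regions $W_k\ge1$ and $P_k\ge1$ obey (\ref{dot1}) as before, since the kernel averaged over $\Sigma_k$ is of order $P_k^{s-2}$ there. The regions $W_k<1$ and $P_k<1$ contribute at most $Ce_k$, where $e_k=\E[W_k^{\theta-2}S_k]$. Indeed their kernels are at most $Cy^{\theta-2}$, and $\E[P_k^{\theta-2}\tilde S_k]=2e_k\E W_k^\theta\le2e_k$.

By (\ref{neg}),
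\[
e_{k+1}=b^{1-\theta}\E[(P_k+\Sigma_k)^{\theta-2}\tilde S_k]\le C\,\E[(1+P_k)^{\theta-2}\tilde S_k]\le C\min(\dot V_k,\dot v_{k+1}).
\]
The last step uses two facts. First, $\Prob(\Sigma_k\ge c)\ge1/2$, so the averaged kernel of $\dot V_k$ is at least $c(1+P_k)^{\theta-2}$. Second, $\dot v_{k+1}$ is a constant multiple of $\E[(P_k+\Sigma_k)^{\theta-1}\tilde S_k]$, which is at least $\E[(P_k+b-1)^{\theta-1}\tilde S_k]$ by Jensen's inequality.

So the first bound in (\ref{dot1}) holds, and the other two hold with an extra term $Ce_k$. Over a block starting at $k$, these terms sum to at most $C\dot v_k+C\sum\dot V_j\le C\dot v_k$. Hence (\ref{flux}), (\ref{p}) and (\ref{q}) are unchanged.

The Gaussian Poincar\'e inequality $\Var\,\Phi\le\E|\nabla\Phi|^2$ gives $v_k\le\Var\,W_k^{(1+\theta)/2}\le C\dot v_k$. This is (\ref{nondeg}), so $\kappa\ne0$ by the argument of Section \ref{pos}. Since $F>0$ above $\beta_c$, (\ref{sign}) gives $\kappa>0$.

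The scaling limit and (\ref{nstar}) therefore hold for the directed polymer. As $\E z_n^s=\E W_n^{1+s}$, this proves the statements of Theorem 2 on the moments and the convergence $W_n\to1$.

\subsection{Singularity of the free energy}

By the arithmetic-geometric inequality, $-2^{-n}\E\ln W_n$ decreases to $f$. So $f\le C2^{-n}$ whenever (\ref{neg}) holds at time $n$. This gives $f(\beta_c)=0$. By Section \ref{len}, it also gives $f(\beta_c+N^{-2})\le C2^{-Nt}$ for every $t<\pi/\omega$ and large $N$.

For the converse, fix $\delta\in(0,1)$ and let $n=n_*(\beta_c+(1-\delta)N^{-2})$. On the interval $[\beta_c+(1-\delta)N^{-2},\beta_c+N^{-2}]$, the function $a(\beta)=\E\ln(z_n/b)$ exceeds $1$. The mean value theorem for $1/a$ gives a point $\beta'$ of this interval where $\dot a\le a^2N^2/\delta$. We work at $\beta'$.

All paths of the lattice are equivalent by symmetry. So $z_n$ has the law of $W_n$ with the energies shifted by $-\beta'$ along one fixed path. The Poincar\'e inequality and (\ref{ibp}) then give
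\[
\Var(\ln z_n)\le\beta'\,\E[S_n/W_n]=\beta'\dot a\le Ca^2N^2/\delta .
\]
Now $\ln(z_{n+k}/b)$ stochastically dominates a sum of $2^k$ independent copies of $\ln(z_n/b)$. Let $R=4e^2b$. By Chebyshev's inequality, $\Prob(z_{n+k}\le R)\le1/R$ for some $k$ with $2^k\le CN^2/\delta$. Therefore
\[
\E\sqrt{W_{n+k}}\le\Prob(z_{n+k}\le R)^{1/2}+R^{-1/2}\le\frac1{e\sqrt b}.
\]
The recursion (\ref{dp}) gives $\sqrt b\,\E\sqrt{W_{j+1}}\le(\sqrt b\,\E\sqrt{W_j})^2$. By Jensen's inequality and monotonicity in $\beta$,
\[
f(\beta_c+N^{-2})\ge f(\beta')\ge2^{-n-k}\ge c\,\delta N^{-2}\,2^{-n}.
\]
By (\ref{nstar}), $n\sim\pi N/(\omega\sqrt{1-\delta})$, and $\delta$ is arbitrary. So $\beta_c$ is indeed the critical point of $f$, and Theorem 2 holds with $K'=\pi\ln2/\omega$.

\section{Comparison with hypercubic lattices}\label{hyper}

Two independent paths on the diamond lattice of length $L$ share their bond at a given step with probability $L^{-1/\theta}$. For walks in $d$ transverse dimensions, the corresponding probability is of order $L^{-d/2}$. Thus $\theta$ plays the role of $2/d$.

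With this correspondence, our critical order $1+\theta$ matches the value $1+2/d$ established by Junk and Lacoin for $d\ge3$; see \cite{JL} and the references there. For Gaussian disorder they bound the free energy between quantities of the form $\exp[-(\beta-\beta_c)^{-\gamma+o(1)}]$, with $\gamma=1$ and $\gamma=1/3$. An approximate Kosterlitz-Thouless flow for this transition is discussed in \cite{MN}. The exponent $1/2$ of Theorem 2 lies inside the rigorous range.

The critical states nevertheless differ. In $d\ge3$ the critical moment diverges with the length \cite{JL}, whereas here it tends to $1$. Our proofs rely on the exact recursion, and we make no claim for hypercubic lattices.

\section{Conclusion}\label{concl}

In both models the critical flow converges to the high-temperature fixed point, but only algebraically in $n$. What remains of the disorder is a tail whose amplitude decays as $n^{-2}$, in the sense of (\ref{profile}).

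The self-consistency condition $2\E(z/b)^\mu=1$ of \cite{MG} survives in the limit, with $z=1$ and $\mu=\theta$. For $b=5$ the exact tail indices are $\theta=0.4306\ldots$ and $1+\theta=1.4306\ldots$, to be compared with the measured values $0.45$ and $1.6$. On the low-temperature side, the logarithm of the correlation length diverges as $(\beta-\beta_c)^{-1/2}$. The finite values of $\nu$ reported in \cite{MG} can therefore only be effective exponents.

We have not treated the wetting model with $b<2+\sqrt2$ when its quenched and annealed critical points coincide, nor the directed polymer with $b=3$.

\appendix
\section{Two bounds for the toy recursion}

Let $\xi_k\ge0$ obey (\ref{toy}), and suppose that $\E\xi_k\le4$ for $0\le k\le M$. Then, with $y$ ranging over the positive integers,
\begin{align}
\Prob(\xi_k\ge y)&\le8\cdot2^{-y}&&\text{if }k+y\le M,\label{A1}\\
\ell\sum_{\ell\le y<2\ell}2^y\,\Prob(\xi_0\ge y)&\le1536&&\text{if $\ell\le M/12$ is a power of two.}\label{A2}
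\end{align}

For $j\ge0$, superadditivity gives $\E(\xi_{k+1}-j)^+\ge2\E(\xi_k-j-1)^+$. Hence $\E(\xi_k-j)^+\le4\cdot2^{-j}$ when $k+j\le M$. Taking $j=y-1$ proves (\ref{A1}).

For (\ref{A2}), note that the hypothesis survives if the variables are lowered at any time. For integer variables, the weights $a_k(y)=2^y\Prob(\xi_k=y)$ satisfy
\begin{equation}
a_{k+1}(y)=\Prob(\xi_k=0)\,a_k(y+1)+\frac12\sum_{i+j=y+1,\ i,j\ge1}a_k(i)a_k(j)\qquad(y\ge1). \label{arec}
\end{equation}
Say that an integer law has type $(\ell,\Gamma)$ if it is carried by $\{0\}\cup[\ell,2\ell)$ and the weights on $[\ell,2\ell)$ sum to at least $\Gamma/\ell$. Start from such a law, with $\ell\ge8$ a power of two and at least $12\ell$ steps available. We proceed in two stages.

(i) Run $\ell/2$ steps. By (\ref{A1}), $\Prob(\xi_k>0)\le2^k\Prob(\xi_0\ge\ell)\le8\cdot2^{k-\ell}$. So the product of the factors $\Prob(\xi_k=0)$ is at least $1/2$, and the interval $[\ell-k,2\ell-k)$ has weight at least $\Gamma/2\ell$ at time $k$. At each step, the quadratic term of (\ref{arec}) creates from it a weight at least $\Gamma^2/8\ell^2$. At least half of this weight is carried to time $\ell/2$, when it lies in $[\ell,4\ell)$. The total is at least $\Gamma^2/32\ell$. So one of the six intervals $[j\ell/2,(j+1)\ell/2)$, $2\le j\le7$, has weight at least $\Gamma^2/192\ell$.

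(ii) Lower all values outside this interval to $0$, and run $(j-1)\ell/2$ further steps. By the same estimate, at least half of the weight reaches $[\ell/2,\ell)$. Lower all other values to $0$.

The result has type $(\ell/2,\Gamma^2/768)$. At most $4\ell$ steps were used, so at least $12(\ell/2)$ remain. If $\Gamma\ge768$, we can iterate until we reach type $(\ell',768)$ with $\ell'\le4$. But (\ref{A1}) bounds each weight by $8$, which forces $\Gamma\le8\ell'^2\le128$ for such a type. Hence $\Gamma<768$ in all cases.

Finally, lower $\xi_0$ to $\min(\lfloor\xi_0\rfloor,2\ell-1)1_{\xi_0\ge\ell}$. The sum in (\ref{A2}) is at most twice the total weight of this law on $[\ell,2\ell)$. This proves (\ref{A2}).

\begin{thebibliography}{99}
\bibitem{MG} C. Monthus and T. Garel, {\it Critical points of quadratic renormalizations of random variables and phase transitions of disordered polymer models on diamond lattices}, arXiv:0710.0735.
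\bibitem{TC} L.-H. Tang and H. Chat\'e, Phys. Rev. Lett. {\bf 86}, 830 (2001).
\bibitem{DR} B. Derrida and M. Retaux, J. Stat. Phys. {\bf 156}, 268 (2014).
\bibitem{HMP} Y. Hu, B. Mallein and M. Pain, Commun. Math. Phys. {\bf 375}, 605 (2020).
\bibitem{Lyu} Y. Lyu, {\it Near-critical asymptotics and duality in the generalized Derrida-Retaux model}, arXiv:2612.43589. The result on the integer model is reference 12 there.
\bibitem{CEGM} P. Collet, J.-P. Eckmann, V. Glaser and A. Martin, Commun. Math. Phys. {\bf 94}, 353 (1984).
\bibitem{CDDHLS} X. Chen, V. Dagard, B. Derrida, Y. Hu, M. Lifshits and Z. Shi, Ann. Probab. {\bf 49}, 637 (2021).
\bibitem{ACHS} E. A\"{\i}d\'ekon, X. Chen, Y. Hu and Z. Shi, {\it The decay rate of the sustainability probability of critical Derrida-Retaux systems}, arXiv:2612.25036.
\bibitem{DHV} B. Derrida, V. Hakim and J. Vannimenus, J. Stat. Phys. {\bf 66}, 1189 (1992).
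\bibitem{GLT} G. Giacomin, H. Lacoin and F. L. Toninelli, {\it Hierarchical pinning models, quadratic maps and quenched disorder}, arXiv:0711.4649.
\bibitem{GLT2} G. Giacomin, H. Lacoin and F. L. Toninelli, {\it Marginal relevance of disorder for pinning models}, arXiv:0811.0723.
\bibitem{LT} H. Lacoin and F. L. Toninelli, {\it A smoothing inequality for hierarchical pinning models}, in Spin Glasses: Statics and Dynamics (Birkh\"auser, 2009).
\bibitem{CD} B. Derrida and R. B. Griffiths, Europhys. Lett. {\bf 8}, 111 (1989); J. Cook and B. Derrida, J. Stat. Phys. {\bf 57}, 89 (1989).
\bibitem{LM} H. Lacoin and G. Moreno Flores, {\it Directed polymers on hierarchical lattices with site disorder}, arXiv:0906.0992.
\bibitem{CDHLS} X. Chen, B. Derrida, Y. Hu, M. Lifshits and Z. Shi, {\it A max-type recursive model: some properties and open questions}, in Sojourns in Probability Theory and Statistical Physics III (Springer, 2019).
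\bibitem{CDDS} X. Chen, V. Dagard, B. Derrida and Z. Shi, J. Phys. A {\bf 53}, 175202 (2020).
\bibitem{Ben} C. Bennewitz, Commun. Math. Phys. {\bf 218}, 131 (2001).
\bibitem{Bir} M. Birkner, Electron. Commun. Probab. {\bf 9}, 22 (2004).
\bibitem{JL} S. Junk and H. Lacoin, {\it The near-critical behavior for directed polymers in dimensions $d\ge3$}, arXiv:2612.34815.
\bibitem{MN} E. McCulloch and A. Nahum, {\it Bayesian tracking of a diffusing target in two and three dimensions}, arXiv:2609.00144.
\end{thebibliography}

\end{document}
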